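\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{prob}[prop]{Problem}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Conf}{\mathrm{Conf}_n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title{The number of relative equilibria of point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, for every $n$, the number of complex relative equilibria of $n$ point vortices in the plane with generic circulations. We also count the relative equilibria of total circulation zero and the self-similar configurations of a given non-radial spiral type.
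\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Configurations of point vortices that move without changing shape have been studied since the time of Helmholtz and Kelvin; see \cite{Aref} for a survey. Those that rotate are the central configurations of the logarithmic potential. Their enumeration is the vortex counterpart of a classical problem of celestial mechanics, whose finiteness part is the sixth problem on Smale's list \cite{Smale}. This paper carries out the enumeration over $\CC$ for any number of vortices with generic circulations.

Let $z_1,\dots,z_n\in\CC$ be distinct points with nonzero real circulations $\Gamma_1,\dots,\Gamma_n$. Write $z_{ij}=z_i-z_j$, and put
$$F(z)_i=\sum_{j\ne i}\frac{\Gamma_j}{z_{ij}},\qquad
T=\sum_i\Gamma_i,\qquad L=\sum_{i<j}\Gamma_i\Gamma_j .$$
The equation of motion is $2\pi\sqrt{-1}\,d\bar z/dt=F(z)$. A configuration is an \emph{equilibrium} if $F(z)=0$, which forces $L=0$. It \emph{translates rigidly} if the $F(z)_i$ are equal and nonzero, which forces $T=0$. The other configurations that keep their shape satisfy, for a suitable choice of origin,
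$$F(z)=\lambda\bar z,\qquad \lambda\ne0 .$$
For real $\lambda$ they rotate uniformly and are called \emph{relative equilibria}. For other $\lambda$ they collapse or expand self-similarly, along spirals whose type is recorded by $\kappa=\lambda/\bar\lambda$.

With $w=\lambda\bar z$, the last equation and its conjugate become the algebraic system
\begin{equation}\label{sys}
w=F(z),\qquad z=\kappa F(w).
\end{equation}
From now on $z$ and $w$ are independent configurations, and $\Gamma_i$, $\kappa$ are nonzero complex numbers. The group $\CC^*$ acts on the solutions by $(z,w)\mapsto(tz,t^{-1}w)$. We denote by $S(\Gamma,\kappa)$ the quotient, that is, the scheme of solutions with $z_{12}=1$. The points of
$$S(\Gamma)=S(\Gamma,1)$$
are the \emph{complex relative equilibria}. For real $\Gamma$, the relative equilibria modulo translations, rotations and dilations form a subset of $S(\Gamma)$.

In 1987 O'Neil \cite{ON1} proved that, for almost all admissible circulations, there are $(n-2)!$ equilibria, $(n-1)!$ rigidly translating configurations, and at most $n!/2$ collinear relative equilibria. Each of these counts concerns equations in $z$ alone. The coupled system \eqref{sys} remained.

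\begin{prob}\label{problem}
Show that $S(\Gamma)$ is finite for generic $\Gamma$, and find its number of points.
\end{prob}

For $n=3$ there are the two equilateral and the three collinear solutions. For $n=4$, O'Neil \cite{ON2} obtained the upper bound $56$ under a genericity assumption, and Hampton and Moeckel \cite{HM} and Yu \cite{Yu} proved finiteness theorems that cover special circulations. Yu and Zhu \cite{YZ} studied finiteness for $n=5$ by the method of Albouy and Kaloshin \cite{AK}. We know of no determination of the number for any $n\ge5$. Some restriction on $\Gamma$ is necessary, since Roberts' continuum of five-body relative equilibria \cite{Rob} also exists for vortices.

We solve Problem \ref{problem} for all $n$, counting solutions with multiplicity. Let $c(n,p)$ be the number of permutations of $n$ letters with $p$ cycles, and let $d_p=\binom p{\lfloor p/2\rfloor}$.

\begin{theo}\label{main}
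Let $n\ge3$. For generic $\Gamma\in\CC^n$ there are finitely many complex relative equilibria, and their number, counted with multiplicity, is
\begin{equation}\label{closed}
N_n=(n-2)!\sum_{p=1}^n(-1)^p\bigl((n-1)d_p-n\,d_{p-1}\bigr)\,c(n,p).
\end{equation}
For every $\Gamma\in(\CC^*)^n$, the multiplicities of the isolated points of $S(\Gamma)$ add up to at most $N_n$. As $n\to\infty$,
\begin{equation}\label{asym}
N_n\sim\frac{3}{16\sqrt\pi}\cdot\frac{(n!)^2}{(\log n)^{3/2}} .
\end{equation}
\end{theo}

The count holds whenever the $\Gamma_i$ are algebraically independent over $\QQ$. Finiteness holds as soon as the products $\Gamma_i\Gamma_j$, $i<j$, are linearly independent over $\QQ$. In particular, for almost all real circulations there are at most $N_n$ physical relative equilibria.

The hypersurfaces $T=0$ and $L=0$ need separate treatment. The second is the only place where \eqref{sys} has solutions with $\kappa\ne1$.

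\begin{theo}\label{special}
Let $n\ge3$.
\begin{enumerate}
\item For generic $\Gamma$ with $T=0$, the scheme $S(\Gamma)$ is finite of length $N_n-((n-1)!)^2$.
\item Suppose that $\kappa\in\CC^*$ is not a negative rational number. For generic $\Gamma$ with $L=0$, the scheme $S(\Gamma,\kappa)$ is finite of length $N_n-((n-2)!)^2$.
\end{enumerate}
For every $\Gamma\in(\CC^*)^n$ on the respective hypersurface, these numbers bound the total multiplicity of the isolated solutions.
\end{theo}

Physical configurations have $|\kappa|=1$, so part (2) omits only the purely radial motion $\kappa=-1$. The first values are as follows.
$$
\begin{array}{c|rrrrr}
n&3&4&5&6&7\\ \hline
\text{generic}&5&56&1104&33384&1427880\\
T=0&1&20&528&18984&909480\\
L=0&4&52&1068&32808&1413480
\end{array}
$$
Thus O'Neil's bound $56$ is the exact complex count. We do not decide whether the generic solutions are all simple, or how many of them can be physical. Nor do we prove finiteness for all positive circulations.

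The proof has three steps. We first identify $S(\Gamma)$ with the zero scheme of a logarithmic one-form on an affine variety $X$, and show that this form has no zeros at infinity. The number of solutions is then the Euler characteristic of $X$. This principle comes from work on Varchenko's conjecture by Orlik and Terao \cite{OT} and Silvotti \cite{Sil}; see also Huh \cite{Huh}.

Next we compute $\chi(X)$ by inclusion--exclusion over the collisions in $z$ and in $w$. Let $\cP_n$ be the set of partitions of $[n]=\{1,\dots,n\}$, and put
$$\mu(\pi)=\prod_{B\in\pi}(-1)^{|B|-1}(|B|-1)! .$$
Two partitions $\pi,\tau$ define a bipartite multigraph. Its left vertices are the blocks of $\pi$, its right vertices are the blocks of $\tau$, and each $i\in[n]$ is an edge joining the two blocks that contain it. Let $\nu(\pi,\tau)$ be the largest size of a matching in this graph. We shall find that $\chi(X)$ equals
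\begin{equation}\label{def}
N_n=\sum_{\pi,\tau\in\cP_n}\mu(\pi)\,\mu(\tau)\,\nu(\pi,\tau).
\end{equation}
We take \eqref{def} as the definition of $N_n$ for all $n\ge1$.

The main step is to evaluate this sum.

\begin{prop}\label{key}
Let $x=1-e^{-t}$, and let $I_0$, $I_1$ be the modified Bessel functions. Then
$$\sum_{n\ge1}\frac{N_n\,x^{n-1}}{n!\,(n-1)!}=g(t)+\int_0^tg(t')\,dt',
\qquad g(t)=\frac{I_0(2t)-I_1(2t)-e^{-2t}}{1-e^{-t}} .$$
\end{prop}

We prove it by cutting each graph into two pieces, following Dulmage and Mendelsohn \cite{DM}. Edges may join the two pieces, so the exponential generating series does not factor. A suitable series in inverse factorials does. The two factors can then be read off from the logarithm of their product, as in the Wiener--Hopf proof of Spitzer's identity \cite{Spi}.

\subsection{Terminology}

Varieties and schemes are over $\CC$, and $\chi$ is the topological Euler characteristic. The multiplicity of an isolated point of a scheme is the length of its local ring. We write $\Conf\subset\CC^n$ for the set of vectors with distinct coordinates, and $\one=(1,\dots,1)$. Except in Section~3, we assume $n\ge3$.

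The circulations range over one of the three irreducible varieties
$$P=\CC^n,\qquad P=\{T=0\},\qquad P=\{L=0\}.$$
A statement holds for \emph{generic} $\Gamma\in P$ if it holds on a dense Zariski open subset. Let $k\subset\CC$ be the algebraic closure of $\QQ(\kappa)$. We call $\Gamma\in P$ \emph{very general} if every polynomial over $k$ that vanishes at $\Gamma$ vanishes on $P$. Since $k$ is countable, every dense Zariski open subset of $P$ contains such points.

The schemes $S(\Gamma,\kappa)$ are the fibers of a morphism of finite type defined over $k$. The fiber at a very general point is a base change of the fiber at the generic point of $P$ over $k$. If it is finite of length $N$, then the morphism is finite and flat of degree $N$ over a dense open subset. So each generic count may be proved at a single very general point.

\section{Relative equilibria and logarithmic forms}

In this section we express the length of $S(\Gamma)$ as an Euler characteristic.

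\subsection{The one-form}

Put
$$\langle z,w\rangle=\sum_i\Gamma_iz_iw_i,\qquad
\theta(z)=\sum_{i<j}\Gamma_i\Gamma_j\,d\log z_{ij}.$$
Then $\theta(z)=\langle F(z),dz\rangle$. Contracting with the translation and dilation vector fields gives
\begin{equation}\label{euler}
\langle F(z),\one\rangle=0,\qquad \langle F(z),z\rangle=L .
\end{equation}
Hence a solution of \eqref{sys} satisfies $L=\langle z,w\rangle=\kappa L$. We assume from now on that $(1-\kappa)L=0$.

\begin{lemm}\label{form}
The scheme $S(\Gamma,\kappa)$ is the zero scheme of the one-form
$$\Omega=\theta(z)+\kappa\,\theta(w)-d\langle z,w\rangle$$
on the smooth variety $\{(z,w)\in\Conf\times\Conf\mid z_{12}=1\}$.
\end{lemm}

\begin{proof}
We have $\Omega=\langle F(z)-w,dz\rangle+\langle\kappa F(w)-z,dw\rangle$, so the zero scheme of $\Omega$ on $\Conf\times\Conf$ is given by \eqref{sys}. The form is $\CC^*$-invariant, and its contraction with the generator of the action is $(1-\kappa)L=0$. It is therefore pulled back from the quotient, which is the slice $z_{12}=1$.
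\end{proof}

\subsection{Removing translations and dilations}

Let
$$V=\one^\perp/(\one^\perp\cap\CC\one),$$
where the orthogonal is taken for $\langle\,,\rangle$. If $T\ne0$, then $V=\one^\perp\cong\CC^n/\CC\one$ has dimension $n-1$. If $T=0$, then $V$ has dimension $n-2$. In both cases the pairing is nondegenerate on $V$, and the $z_{ij}$ are nonzero linear forms that span $V^*$. We set
$$M=\{z\in V\mid z_{12}=1,\ z_{ij}\ne0\text{ for all }i<j\},$$
which we also regard as an open subset of $\PP(V)$. Let $Q$ be the function $\langle z,w\rangle$ on $M\times M$, and let
$$D=\{Q=0\},\qquad X=(M\times M)\setminus D .$$
The hypersurface $\langle z,w\rangle=0$ in $\PP(V)\times\PP(V)$ is smooth, so $dQ$ does not vanish on $D$.

\begin{lemm}\label{reduce}
\begin{enumerate}
\item If $L\ne0$, then $S(\Gamma)$ is isomorphic to the zero scheme on $X$ of
$$\omega_X=\sum_{i<j}\Gamma_i\Gamma_j\,d\log\frac{z_{ij}w_{ij}}{Q}.$$
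\item Let $L=0$. Suppose that $Q(z,w)\ne0$ whenever $z$ and $w$ are both zeros of $\theta$ on $M$. Then $S(\Gamma,\kappa)$ is isomorphic to the zero scheme on $D$ of
$$\omega_D=\bigl(\theta(z)+\kappa\,\theta(w)\bigr)\big|_D .$$
\end{enumerate}
\end{lemm}

\begin{proof}
The map $F$ is translation invariant and takes values in $\one^\perp$. So \eqref{sys} makes sense as a system on $V\times V$, and every solution in $\Conf\times\Conf$ projects to a solution of that system. This projection is an isomorphism of schemes, with inverse $(z,w)\mapsto(\kappa F(w),F(z))$. Since the pairing on $V$ is nondegenerate, the proof of Lemma \ref{form} applies to $V\times V$.

Write a point of the slice $z_{12}=1$ as $(z,tw)$, with $(z,w,t)\in M\times M\times\CC^*$. In these coordinates
$$\Omega=\bigl(\theta(z)+\kappa\,\theta(w)-t\,dQ\bigr)+\Bigl(\frac{\kappa L}t-Q\Bigr)dt .$$
If $L\ne0$, then $\kappa=1$. The second summand vanishes exactly when $Q$ is invertible and $t=L/Q$. Substituting this in the first summand gives $\omega_X$.

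If $L=0$, the equations are $Q=0$ and $\theta(z)+\kappa\,\theta(w)=t\,dQ$. Allow $t$ to range over all of $\CC$. Since $dQ$ trivializes the conormal bundle of $D$, forgetting $t$ identifies the resulting scheme with the zero scheme of $\omega_D$. By the hypothesis, it has no point with $t=0$.
\end{proof}

\subsection{Counting zeros}

The next lemma is the principle of \cite{OT,Sil,Huh} in the form that we need.

\begin{lemm}\label{count}
Let $Y$ be a smooth closed subvariety, of pure dimension $e$, of a torus with coordinates $f_1,\dots,f_m$. Let $\omega=\sum u_l\,d\log f_l$ with $u_l\in\CC$. Suppose that $\sum u_l\ord(f_l)\ne0$ for every divisorial valuation $\ord$, on any component of $Y$, for which the $\ord(f_l)$ are not all zero. Then the zero scheme of $\omega$ on $Y$ is finite of length $(-1)^e\chi(Y)$.
\end{lemm}

\begin{proof}
Choose a smooth projective compactification $\overline Y$ whose boundary $\Delta$ is a simple normal crossing divisor. Along each component of $\Delta$, some $f_l$ has a zero or a pole. Otherwise the rational inverse of the inclusion $Y\subset\overline Y$ would be regular at a point of $\Delta$, because $Y$ is closed in the torus.

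So the residue of $\omega$ along each component of $\Delta$ is a nonzero constant. As a section of $\Omega^1_{\overline Y}(\log\Delta)$, the form $\omega$ therefore has no zero on $\Delta$. Its zero scheme is projective and contained in the affine variety $Y$, hence is finite. Its length is the degree of $c_e(\Omega^1_{\overline Y}(\log\Delta))$. By the logarithmic Gauss--Bonnet formula \cite{Sil}, this degree is $(-1)^e\chi(Y)$.
\end{proof}

The functions $z_{ij}$ and $w_{ij}$ embed $M\times M$ and $D$ as closed subvarieties of a torus. Together with $Q$, they do the same for $X$. Our exponents $u_l$ are far from generic, since those of $z_{ij}$ and $w_{ij}$ are proportional. The following observation makes up for this.

\begin{lemm}\label{ultra}
Let $\ord$ be a divisorial valuation on an irreducible subvariety of $M\times M$, and put $a_{ij}=\ord(z_{ij})$ and $b_{ij}=\ord(w_{ij})$. Suppose that $\kappa\in\CC^*$ is not a negative rational number, and that $a_{ij}+\kappa b_{ij}$ does not depend on the pair $i<j$. Then all $a_{ij}$ and $b_{ij}$ vanish.
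\end{lemm}

\begin{proof}
Since $a_{12}=b_{12}=0$, we have $a_{ij}=-\kappa b_{ij}$ for all pairs. This settles the case $\kappa\notin\QQ$.

Let $\kappa>0$. Since $z_{ij}+z_{jl}+z_{li}=0$, the minimum of $a_{ij},a_{jl},a_{li}$ is attained at least twice. The same holds for $b$, so the maximum of $a_{ij},a_{jl},a_{li}$ is also attained at least twice. Thus $a$ is constant on every triangle. It follows that $a=0$, and then $b=0$.
\end{proof}

\begin{prop}\label{finite}
If the products $\Gamma_i\Gamma_j$, $i<j$, are linearly independent over $\QQ$, then $S(\Gamma)$ is finite of length $\chi(X)$.
\end{prop}

\begin{proof}
The hypothesis implies $L\ne0$, so Lemma \ref{reduce}(1) applies. For a divisorial valuation on $X$, the sum in Lemma \ref{count} is
$$\sum_{i<j}\Gamma_i\Gamma_j\bigl(a_{ij}+b_{ij}-\ord(Q)\bigr).$$
If it vanishes, then $a_{ij}+b_{ij}=\ord(Q)$ for all pairs. Lemma \ref{ultra} then gives $a=b=0$, and so $\ord(Q)=0$. Thus Lemma \ref{count} applies. The dimension of $X$ is even, which gives the sign.
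\end{proof}

\section{Partitions and matchings}

We now compute $\chi(X)$ by allowing the vortices to collide.

\subsection{Inclusion--exclusion}

Order $\cP_n$ by refinement. Let $\hat0$ be the partition into singletons, $\hat1$ the partition with one block, and $|\pi|$ the number of blocks of $\pi$. The number $\mu(\pi)$ is the value $\mu(\hat0,\pi)$ of the M\"obius function, and
\begin{equation}\label{charpoly}
\sum_\pi\mu(\pi)\,u^{|\pi|}=u(u-1)\cdots(u-n+1);
\end{equation}
see \cite[Chapter 3]{Sta}. In particular $\sum_\pi\mu(\pi)=0$.

Let $V_\pi\subset V$ be the subspace on which $z_{ij}=0$ whenever $i$ and $j$ lie in one block of $\pi$. For subspaces $A$ and $A'$, we write $\rk(A,A')$ for the rank of $\langle\,,\rangle$ on $A\times A'$.

\begin{lemm}\label{moebius}
For all $\Gamma\in(\CC^*)^n$,
$$\chi(X)=\sum_{\pi,\tau}\mu(\pi)\mu(\tau)\rk(V_\pi,V_\tau).$$
If $T\ne0$, then $\chi(M)=(-1)^n(n-2)!$.
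\end{lemm}

\begin{proof}
A point $z\in\PP(V)$ lies in $\PP(V_\pi)$ exactly when $\pi$ refines the partition defined by the relation $z_{ij}=0$. So the indicator function of $M\subset\PP(V)$ is $\sum_\pi\mu(\pi)1_{\PP(V_\pi)}$. By additivity of $\chi$,
$$\chi(X)=\sum_{\pi,\tau}\mu(\pi)\mu(\tau)\,
\chi\bigl(\{(z,w)\in\PP(V_\pi)\times\PP(V_\tau)\mid\langle z,w\rangle\ne0\}\bigr).$$
The set in braces is a bundle of affine spaces over $\PP(V_\pi)\setminus\PP(V_\pi\cap V_\tau^\perp)$. Its Euler characteristic is therefore
$$\dim V_\pi-\dim(V_\pi\cap V_\tau^\perp)=\rk(V_\pi,V_\tau).$$

If $T\ne0$, then $\dim V_\pi=|\pi|-1$, so $\chi(M)=\sum_\pi\mu(\pi)(|\pi|-1)$. This is the derivative of \eqref{charpoly} at $u=1$.
\end{proof}

\subsection{Generic ranks}

Let $W_\pi\subset\CC^n$ be the space of vectors that are constant on the blocks of $\pi$.

\begin{lemm}\label{rank}
Let $\Gamma$ be very general in one of the three varieties $P$. Then $\rk(W_\pi,W_\tau)=\nu(\pi,\tau)$, unless $P=\{T=0\}$ and $\pi=\tau=\hat1$.
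\end{lemm}

\begin{proof}
In the bases given by the blocks $B\in\pi$ and $C\in\tau$, the pairing has entries $\sum_{i\in B\cap C}\Gamma_i$. Regard the $\Gamma_i$ as indeterminates. The nonzero entries are sums over disjoint sets, so they are algebraically independent. Hence a minor is a nonzero polynomial exactly when its rows can be matched to its columns in the graph of $(\pi,\tau)$. This proves the lemma for $P=\CC^n$.

For the other two cases, take a nonzero minor of size $\nu(\pi,\tau)$. We must show that it is not divisible by $L$, respectively by $T$. Let $B$ be a block of $\pi$ or of $\tau$. The minor is homogeneous of degree $0$ or $1$ in the variables $\Gamma_i$, $i\in B$, and so is each of its factors.

The polynomial $L$ does not have this property. If $|B|\ge2$, it has a monomial of degree $2$ in these variables. If $|B|=1$, it has monomials of degrees $0$ and $1$, because $n\ge3$. The polynomial $T$ has the property only when $B=[n]$.
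\end{proof}

\begin{coro}\label{chi}
If $\Gamma$ is very general in $\CC^n$ or in $\{L=0\}$, then $\chi(X)=N_n$.
\end{coro}

\begin{proof}
Here $T\ne0$, so $\CC^n=V\oplus\CC\one$ is an orthogonal sum, and $W_\pi=V_\pi\oplus\CC\one$. Hence $\rk(V_\pi,V_\tau)=\nu(\pi,\tau)-1$. Now apply Lemma \ref{moebius} and $\sum_\pi\mu(\pi)=0$.
\end{proof}

\section{The generating series of matching numbers}

This section proves Proposition \ref{key}. It is convenient to replace partitions by permutations. For permutations $\alpha,\beta$ of a finite set, let $G(\alpha,\beta)$ be the graph attached to their partitions into cycles, and let $\nu(\alpha,\beta)$ be its matching number. Write $c(\alpha)$ for the number of cycles of $\alpha$. The signs of the permutations with cycle partition $\pi$ add up to $\mu(\pi)$, so
\begin{equation}\label{perm}
N_n=\sum_{\alpha,\beta\in\mathfrak S_n}(-1)^{c(\alpha)+c(\beta)}\,\nu(\alpha,\beta).
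\end{equation}

\subsection{Factorial series}

Let $(s)_n=s(s+1)\cdots(s+n-1)$. We expand $1/(s)_n$ in powers of $s^{-1}$, and define
$$\cG(u,v,y;s)=\sum_{n\ge0}\frac1{n!\,(s)_n}
\sum_{\alpha,\beta\in\mathfrak S_n}u^{c(\alpha)}v^{c(\beta)}y^{\nu(\alpha,\beta)}
\ \in\ \QQ[u,v,y][[s^{-1}]].$$
At $y=1$ this is the hypergeometric series
$$\cG_1(u,v;s)=\sum_{n\ge0}\frac{(u)_n(v)_n}{n!\,(s)_n}.$$
We need two formal versions of Gauss's summation theorem.

\begin{lemm}\label{gauss}
We have
\begin{equation}\label{ratio}
\frac{\cG_1(u,v;s)}{\cG_1(u,v;s+1)}=\frac{(s-u)(s-v)}{s(s-u-v)},
\end{equation}
and, for integers $h,e\ge0$,
\begin{equation}\label{product}
\sum_{l\ge0}\frac{(h)_l\,(e)_l}{l!\,(s)_{h+e+l}}=\frac1{(s)_h\,(s)_e}.
\end{equation}
\end{lemm}

\begin{proof}
Let $r_n(s)$ be the $n$-th term of $\cG_1$. Then
$$r_n(s+1)=\frac{s\,r_n(s)}{s+n},\qquad
(n+1)\,r_{n+1}(s)=\frac{(u+n)(v+n)\,r_n(s)}{s+n}.$$
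It follows that
$$s(s-u-v)\,r_n(s)-(s-u)(s-v)\,r_n(s+1)=s\bigl(n\,r_n(s)-(n+1)\,r_{n+1}(s)\bigr).$$
Summing over $n$ gives \eqref{ratio}.

A series $f\in1+s^{-1}\QQ[[s^{-1}]]$ is determined by $f(s)/f(s+1)$. For both
$$\cG_1(h,e;s+h+e)\qquad\text{and}\qquad \frac{(s)_{h+e}}{(s)_h(s)_e},$$
this ratio is $(s+h)(s+e)/\bigl(s(s+h+e)\bigr)$. So the two series agree. Dividing by $(s)_{h+e}$ gives \eqref{product}.
\end{proof}

\subsection{Decomposing a pair of permutations}

For a set $U$ of left vertices of a bipartite graph $G$, let $\partial U$ be its set of neighbors, and put $\delta(U)=|U|-|\partial U|$. The K\"onig--Ore formula \cite[Chapter 1]{LP} states that the matching number of $G$ is the number of left vertices minus $\max_U\delta(U)$. We have
$$\delta(U\cap U')+\delta(U\cup U')\ge\delta(U)+\delta(U'),$$
so there is a unique smallest set $U_G$ at which $\delta$ is maximal.

\begin{defi}
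Let $G=G(\alpha,\beta)$. The pair $(\alpha,\beta)$ is \emph{deficient} if $U_G$ consists of all left vertices. It is \emph{saturated} if $U_G$ is empty. The pair of permutations of the empty set has both properties.
\end{defi}

Our graphs have no isolated vertices. So the K\"onig--Ore formula gives
\begin{equation}\label{types}
\begin{aligned}
\nu(\alpha,\beta)&=c(\beta)<c(\alpha)&&\text{for a nonempty deficient pair,}\\
\nu(\alpha,\beta)&=c(\alpha)\le c(\beta)&&\text{for a saturated pair.}
\end{aligned}
\end{equation}
Let $\cA(u,v;s)$ and $\cB(u,v;s)$ be the parts of the sum $\cG(u,v,1;s)$ that come from deficient and from saturated pairs.

\begin{lemm}\label{factor}
$\cG(u,v,y;s)=\cA(u,yv;s)\,\cB(yu,v;s)$.
\end{lemm}

\begin{proof}
Let $G=G(\alpha,\beta)$ and $U=U_G$. Divide the set of edges $[n]$ into three parts:
\begin{itemize}
\item $E_1$, the edges with left end in $U$;
\item $E_2$, the edges with right end outside $\partial U$;
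\item $E_3$, the edges with left end outside $U$ and right end in $\partial U$.
\end{itemize}
For $i=1,2$, erase from the cycles of $\alpha$ and $\beta$ all letters outside $E_i$. This gives permutations $\alpha_i,\beta_i$ of $E_i$, whose graph $G_i$ is the subgraph of $G$ formed by the edges in $E_i$.

The vertex set of $G_1$ is $U\cup\partial U$, and subsets of $U$ have the same neighbors in $G_1$ as in $G$. So $(\alpha_1,\beta_1)$ is deficient. If $U'$ is a set of left vertices disjoint from $U$, then $\delta(U\cup U')\le\delta(U)$, that is,
$$|\partial U'\setminus\partial U|\ge|U'|.$$
Hence every vertex outside $U\cup\partial U$ belongs to $G_2$, and $(\alpha_2,\beta_2)$ is saturated. We obtain
$$c(\alpha)=c(\alpha_1)+c(\alpha_2),\qquad c(\beta)=c(\beta_1)+c(\beta_2),$$
$$\nu(\alpha,\beta)=c(\alpha)-\delta(U)=c(\beta_1)+c(\alpha_2).$$

Conversely, let $[n]=E_1\sqcup E_2\sqcup E_3$, with parts of sizes $h,e,l$. Choose a deficient pair $(\alpha_1,\beta_1)$ on $E_1$ and a saturated pair $(\alpha_2,\beta_2)$ on $E_2$. Insert the letters of $E_3$, one after another, into the existing cycles of $\alpha_2$; this can be done in $(e)_l$ ways. Insert them also into the existing cycles of $\beta_1$; this can be done in $(h)_l$ ways. The result is a pair of permutations of $[n]$. Its graph $G$ is $G_1\sqcup G_2$ together with $l$ edges from left vertices of $G_2$ to right vertices of $G_1$.

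For sets $U_i$ of left vertices of $G_i$, we have
$$\delta_G(U_1\cup U_2)\le\delta_{G_1}(U_1)+\delta_{G_2}(U_2)\le\delta_{G_1}(U_1),$$
with equality when $U_2$ is empty. The last term is maximal only when $U_1$ consists of all left vertices of $G_1$. So this set is $U_G$, and the two constructions are inverse to each other.

There are $n!/(h!\,e!\,l!)$ choices of $E_1,E_2,E_3$. Summing over $l$ by means of \eqref{product} proves the lemma.
\end{proof}

The factorization determines the whole distribution of the matching number.

\begin{coro}\label{log}
We have
$$\log\cG(u,v,y;s)=\sum_{i,j\ge1}\ell_{ij}(s)\,u^iv^jy^{\min(i,j)},$$
where $\ell_{ij}\in s^{-1}\QQ[[s^{-1}]]$ is determined by
\begin{equation}\label{diff}
\ell_{ij}(s)-\ell_{ij}(s+1)=\frac{(i+j-1)!}{i!\,j!\,s^{i+j}} .
\end{equation}
\end{coro}

\begin{proof}
Taking the logarithm of \eqref{ratio} proves the case $y=1$. By Lemma \ref{factor}, $\log\cG_1=\log\cA+\log\cB$. By \eqref{types}, the series $\log\cA$ involves only monomials $u^iv^j$ with $i>j$, and $\log\cB$ involves only those with $i\le j$. So they are the corresponding parts of $\log\cG_1$. Now replace $v$ by $yv$ in the first part and $u$ by $yu$ in the second.
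\end{proof}

\subsection{Proof of Proposition \ref{key}}

We differentiate Corollary \ref{log} at $y=1$ and put $u=v=-1$. This is legitimate because the coefficient of each power of $s^{-1}$ is a polynomial. Since $\cG_1(-1,-1;s)=1+s^{-1}$, formula \eqref{perm} gives
\begin{equation}\label{series}
\sum_{n\ge1}\frac{N_n}{n!\,(s)_n}=\Bigl(1+\frac1s\Bigr)R(s),\qquad
R=\sum_{i,j\ge1}(-1)^{i+j}\min(i,j)\,\ell_{ij}.
\end{equation}

Let $f\mapsto\widehat f$ be the formal Borel transform, which sends $s^{-m}$ to $t^{m-1}/(m-1)!$. It turns the shift $s\mapsto s+1$ into multiplication by $e^{-t}$, and division by $s$ into integration from $0$ to $t$. Since $(s)_{n+1}=s\,(s+1)_n$, induction shows that it sends $1/(s)_n$ to $x^{n-1}/(n-1)!$. By \eqref{series}, it remains to prove that $\widehat R=g$.

Equation \eqref{diff} gives
$$(1-e^{-t})\,\widehat R=\sum_{m\ge1}\frac{(-1)^mt^{m-1}}{m!}\sum_{i=0}^m\binom mi\min(i,m-i).$$
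To evaluate the inner sum, write $2\min(i,m-i)=m-|m-2i|$ and use
$$(m-2i)\binom mi=m\binom{m-1}{i}-m\binom{m-1}{i-1}.$$
The terms with $2i<m$ telescope, and those with $2i>m$ are symmetric to them. So the inner sum is $m(2^{m-1}-d_{m-1})$. Therefore
$$(1-e^{-t})\,\widehat R=J-e^{-2t},\qquad J=\sum_{p\ge0}d_p\frac{(-t)^p}{p!}.$$
The even part of $J$ is $I_0(2t)$ and its odd part is $-I_1(2t)$. This completes the proof. \qed

\section{Proof of the main theorem}

Let $\Gamma\in\CC^n$ be very general, that is, let its coordinates be algebraically independent. By Proposition \ref{finite} and Corollary \ref{chi}, the scheme $S(\Gamma)$ is finite of length $N_n$, as defined in \eqref{def}. The same then holds for generic $\Gamma$.

We next derive \eqref{closed}. Regard $J$ as a series in $x$ through $t=-\log(1-x)$. Then $g=(J-(1-x)^2)/x$ and $dt=dx/(1-x)$. For $n\ge3$, the coefficient of $x^{n-1}$ in Proposition \ref{key} is
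\begin{equation}\label{coef}
\frac{N_n}{n!\,(n-1)!}=[x^n]\,J+\frac1{n-1}\,[x^{n-1}]\,\frac J{1-x}.
\end{equation}
The standard expansion $t^p/p!=\sum_mc(m,p)x^m/m!$ and its derivative give
$$[x^n]\,J=\frac1{n!}\sum_p(-1)^pd_p\,c(n,p),$$
$$[x^{n-1}]\,\frac J{1-x}=\frac1{(n-1)!}\sum_p(-1)^pd_p\,c(n,p+1).$$
Substituting these in \eqref{coef} yields \eqref{closed}.

For \eqref{asym}, note that $J$ is holomorphic for $x\in\CC\setminus[1,\infty)$. As $x\to1$ in this domain, $\operatorname{Re}t\to+\infty$ and $|\operatorname{Im}t|<\pi$. In this range the Bessel functions satisfy
$$I_a(2t)=\frac{e^{2t}}{\sqrt{4\pi t}}\Bigl(1-\frac{4a^2-1}{16t}+O(t^{-2})\Bigr),$$
so
$$J\sim\frac1{8\sqrt\pi}\,(1-x)^{-2}\Bigl(\log\frac1{1-x}\Bigr)^{-3/2}.$$
We use the transfer theorem of Flajolet and Odlyzko \cite{FO}. If a function is holomorphic on this domain and is asymptotic at $x=1$ to $(1-x)^{-a}(-\log(1-x))^b$, with $a$ a positive integer and $b$ real, then its $n$-th coefficient is asymptotic to $n^{a-1}(\log n)^b/(a-1)!$. So the first term on the right of \eqref{coef} is asymptotic to $n/(8\sqrt\pi(\log n)^{3/2})$, and the second to half of this. This proves \eqref{asym}.

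The bound for arbitrary circulations comes from conservation of number. We state it in a form that will be used again in Section~5.

\begin{lemm}\label{conserve}
Let $P'$ be an irreducible variety, $Y$ a smooth variety of dimension $e$, and $Z\subset P'\times Y$ a closed subscheme locally defined by $e$ equations. Suppose that the fiber $Z_p$ is finite of length $N$ for all $p$ in a dense Zariski open set $P''$. Then, for any $p_0\in P'$, the isolated points of $Z_{p_0}$ have total multiplicity at most $N$. If equality holds, then any classical neighborhood of these points contains $Z_p$ for all $p\in P''$ close enough to $p_0$.
\end{lemm}

\begin{proof}
Surround the isolated points by small disjoint balls whose closures contain no other point of $Z_{p_0}$. By Rouch\'e's theorem for holomorphic maps to $\CC^e$, the length of $Z_p$ inside each ball is constant for $p$ near $p_0$. Both assertions follow, since $P''$ is dense in $P'$ in the classical topology.
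\end{proof}

By Lemma \ref{form}, this applies to the schemes $S(\Gamma)$ over $P'=(\CC^*)^n$. Theorem \ref{main} is proved. \qed

\section{The cases $T=0$ and $L=0$}

We finish with the proof of Theorem \ref{special}. Its last assertion follows from the two counts by Lemmas \ref{form} and \ref{conserve}.

\subsection{Total circulation zero}

Let $\Gamma$ be very general in $\{T=0\}$. A quadratic form without square terms cannot be a nonzero multiple of $T$, since the coefficient of $\Gamma_i^2$ in $T\cdot\sum a_j\Gamma_j$ is $a_i$. So the products $\Gamma_i\Gamma_j$, $i<j$, are linearly independent over $\QQ$. By Proposition \ref{finite}, $S(\Gamma)$ is finite of length $\chi(X)$.

Here $V_\pi=(W_\pi\cap\one^\perp)/\CC\one$. If $\pi$ or $\tau$ equals $\hat1$, then
$$\rk(V_\pi,V_\tau)=0=\nu(\pi,\tau)-1 .$$
Suppose that neither does. Divide $W_\pi$ and $W_\tau$ by the kernels of their pairing. By Lemma \ref{rank}, we get a perfect pairing between two spaces of dimension $\nu(\pi,\tau)$. The vector $\one$ is nonzero in both, because no proper nonempty subset of the $\Gamma_i$ has sum zero. Also $\langle\one,\one\rangle=0$. So the pairing between the two hyperplanes $\one^\perp$ has kernel $\CC\one$ on each side, and
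$$\rk(V_\pi,V_\tau)=\nu(\pi,\tau)-2 .$$
Lemma \ref{moebius} and $\sum_\pi\mu(\pi)=0$ now give
$$\chi(X)=N_n+\sum_{\pi=\hat1\ \text{or}\ \tau=\hat1}\mu(\pi)\mu(\tau)
=N_n-\mu(\hat1)^2=N_n-((n-1)!)^2 .$$
This proves part (1).

\subsection{Self-similar configurations}

We first verify the hypothesis of Lemma \ref{reduce}(2).

\begin{lemm}\label{pairs}
For generic $\Gamma$ with $L=0$, we have $Q(z,w)\ne0$ for any two zeros $z,w$ of $\theta$ on $M$.
\end{lemm}

\begin{proof}
For any $\Gamma$ with $L=0$, possibly with zero entries, let $\cE(\Gamma)$ be the subscheme of $\{z\in\Conf\mid z_1=1,\ z_2=0\}$ defined by the $n-2$ equations $F(z)_i=0$, $i\ge3$. Put
$$Q'(z,w)=\sum_{i<j}\Gamma_i\Gamma_j\,z_{ij}w_{ij}
=T\langle z,w\rangle-\langle z,\one\rangle\langle w,\one\rangle .$$
When $T$ and all $\Gamma_i$ are nonzero, translation identifies $\cE(\Gamma)$ with the zero scheme of $\theta$ on $M$, and $Q'$ with $TQ$.

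For generic $\Gamma$ the scheme $\cE(\Gamma)$ has length $(n-2)!$. This is O'Neil's count of equilibria \cite{ON1}. It also follows from Lemmas \ref{count} and \ref{moebius}, because a nonzero form $\sum a_{ij}\Gamma_i\Gamma_j$ with $a_{12}=0$ is not a multiple of $L$.

It is now enough to find one $\Gamma^0$ with $L=0$ such that $\cE(\Gamma^0)$ is finite of length $(n-2)!$ and $Q'$ has no zero on $\cE(\Gamma^0)\times\cE(\Gamma^0)$. Indeed, Lemma \ref{conserve} then proves the assertion on a nonempty classically open subset of $\{L=0\}$. The set where the assertion fails is constructible, so it cannot be Zariski dense.

For $n=3$ take $\Gamma^0=(2,2,-1)$. Then $\cE(\Gamma^0)$ is the reduced point $(1,0,\tfrac12)$, and $Q'=3$.

For $n>3$ we use induction. Take $\Gamma^0=(\Gamma',0)$, where $\Gamma'$ is a generic solution of $L=0$ in $n-1$ variables. The equations with $i<n$ define $\cE(\Gamma')$. The last equation becomes
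$$\sum_{j<n}\Gamma_j\prod_{l<n,\ l\ne j}(z_n-z_l)=0 .$$
This polynomial in $z_n$ has degree $n-2$ and constant nonzero leading coefficient, and it does not vanish at any $z_j$ with $j<n$. So $\cE(\Gamma^0)$ is finite and flat of degree $n-2$ over $\cE(\Gamma')$, and has length $(n-2)!$. Since $\Gamma^0_n=0$, the values of $Q'$ are those for $\Gamma'$. They are nonzero by induction.
\end{proof}

Now let $\Gamma$ be a very general point of $\{L=0\}$ at which Lemma \ref{pairs} holds. By Lemma \ref{reduce}(2), $S(\Gamma,\kappa)$ is the zero scheme of $\omega_D$. For a divisorial valuation on a component of $D$, the sum in Lemma \ref{count} is
$$\sum_{i<j}(a_{ij}+\kappa b_{ij})\,\Gamma_i\Gamma_j .$$
If it vanishes, then this quadratic form over $k$ is a multiple of $L$. So $a_{ij}+\kappa b_{ij}$ is constant, and Lemma \ref{ultra} gives $a=b=0$. Thus Lemma \ref{count} applies to $D$, which has odd dimension $2n-5$. By Lemma \ref{moebius} and Corollary \ref{chi}, the scheme $S(\Gamma,\kappa)$ is finite of length
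$$-\chi(D)=\chi(X)-\chi(M)^2=N_n-((n-2)!)^2 .$$
This proves part (2), and with it Theorem \ref{special}. \qed

\end{document}
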